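# A short proof of the classification of unital embeddings into simple $\mathcal Z$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carrión, Gabe, Schafhauser, Tikuisis and White classified the unital embeddings of a separable nuclear UCT algebra into a simple nuclear $\mathcal Z$-stable algebra, and deduced the unital classification theorem. We give a short proof of both results at full strength. It uses no complemented partitions of unity, no Elliott–Kucerovsky theorem, no $KK$-uniqueness theorem and no $KL$-groups. The same lifting argument covers the purely infinite case, so the Kirchberg–Phillips theorem is not quoted either.

## 1. Introduction

### The invariant

Let $D$ be a unital C\*-algebra. For $h\in M_k(D)_{sa}$, let $\hat h\in\operatorname{Aff}T(D)$ be its unnormalized trace. Let $\rho:K_0(D)\to\operatorname{Aff}T(D)$ be the pairing. If $D$ has no trace, then $\operatorname{Aff}T(D)=0$.

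Write $K^{\rm alg}(D)$ for $U_\infty(D)$ modulo the closure, in the inductive limit topology, of its commutator subgroup. Every element of $\operatorname{Aff}T(D)$ is $\hat h$ for some $h\in D_{sa}$. By Thomsen [Th, Theorem 3.2], there is a natural exact sequence
$$0\to\overline{\rho K_0(D)}\to\operatorname{Aff}T(D)\xrightarrow{\rm Th}K^{\rm alg}(D)\xrightarrow{\ \mathsf a\ }K_1(D)\to0,\qquad {\rm Th}(\hat h)=[e^{2\pi ih}].\tag{1}$$

Let $\mathbb I_n=\{f\in C([0,1],M_n):f(0)\in\mathbb C1,\ f(1)=0\}$. Total $K$-theory $\underline K(D)$ consists of the groups $K_i(D)$ and $K_i(D;\mathbb Z/n)=K_{1-i}(D\otimes\mathbb I_n)$. A *$\Lambda$-morphism* is a family of homomorphisms commuting with the changes of coefficients and with the maps in the exact sequences
$$K_i(D)\xrightarrow{n}K_i(D)\xrightarrow{\mu}K_i(D;\mathbb Z/n)\xrightarrow{\nu}K_{1-i}(D)\xrightarrow{n}K_{1-i}(D).\tag{2}$$

An element of $K_0(D;\mathbb Z/n)$ is the class of a unitary path $u$ in $M_k(D)\otimes M_n$ from some $u_0\otimes1$ to $1$, and $\nu[u]=[u_0]$. Let $\Delta(u)\in\operatorname{Aff}T(D)$ be the de la Harpe–Skandalis determinant of the path [HS], and put
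$$\zeta_n[u]=[u_0]+{\rm Th}(\tfrac1n\Delta(u))\in K^{\rm alg}(D).$$
The right side is additive in $u$. It vanishes for $u=e^{2\pi ih}$, since then $\Delta(u)=-n\hat h_0$, where $h(0)=h_0\otimes 1$. So $\zeta_n$ is a well-defined natural homomorphism, and $\mathsf a\zeta_n=\nu$.

A *morphism* $\underline KT_u(A)\to\underline KT_u(B)$ is a triple $(\underline\alpha,\beta,\gamma)$ intertwining $\rho$, ${\rm Th}$, $\mathsf a$ and all $\zeta_n$. Here $\underline\alpha$ is a $\Lambda$-morphism preserving $[1]$, $\beta$ is a homomorphism of the groups $K^{\rm alg}$, and $\gamma:\operatorname{Aff}T(A)\to\operatorname{Aff}T(B)$ is positive, unital and linear. The morphism is *faithful* if the dual map $\gamma^*:T(B)\to T(A)$ takes values in the faithful traces.

### The theorems

**Theorem 1** ([CGSTW, Theorem B]). *Let $A$ be a unital separable nuclear C\*-algebra satisfying the UCT. Let $B$ be unital, simple, separable, nuclear and $\mathcal Z$-stable. Then $\underline KT_u$ gives a bijection from the approximate unitary equivalence classes of unital embeddings $A\to B$ onto the faithful morphisms $\underline KT_u(A)\to\underline KT_u(B)$.*

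**Theorem 2** ([CGSTW, Corollary C and Theorem A]). *For such $A$ and $B$, every faithful morphism $(\alpha_*,\gamma)$ of the invariants $(K_*,[1],\operatorname{Aff}T,\rho)$ is induced by a unital embedding. If $A$ and $B$ both satisfy both sets of hypotheses, every isomorphism of these invariants is induced by an isomorphism $A\to B$.*

### Previous proofs

The purely infinite case is due to Kirchberg [Ki] and Phillips [Ph]. The finite algebras were first classified in [GLN, EGLN, TWW], building on work of Winter and many others.

The simplest proof I know of in the finite case is that of [CGSTW], with its $\mathcal Z$-stable uniqueness theorem replaced by Szabó's $KK$-uniqueness theorem [Sz]. The addendum to [CGSTW] recommends this route; see also [HW]. Bouwen and Gabe [BG] adapted the method of [CGSTW] to the purely infinite case.

### What is new

We keep Schafhauser's strategy [S1, S2]: classify maps into the quotient of an extension $0\to J\to E\to M\to0$, and then classify their lifts. Three arguments, new as far as I know, replace most of the machinery.

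1. **An embedding replaces absorption** (Proposition 4.3). Add any trivial extension to a separable piece of our extension. The sum maps back into $E$ by a homomorphism that fixes the whole piece. In particular it fixes two given lifts at once, so stable equivalence gives equivalence. This removes:
   - the Elliott–Kucerovsky theorem [EK];
   - the corona factorization property and the Hjelmborg–Rørdam stability theorem;
   - the $KK$-uniqueness theorems, and the $K_1$-injectivity theorems of Jiang and Szabó behind them;
   - the use of stable rank one.

2. **Convexity replaces partitions of unity** (Lemma 5.1). One Hahn–Banach separation passes from finitely many traces to all traces. This removes the complemented partitions of unity of [CETWW]. We prove the tracial classification that we need instead of quoting it from [CETW].

3. **Pure extensions by $K_*(J)$ split** (Lemma 6.1). So total $K$-theory computes $KK(A,J)$ itself. This removes $KL$ and the topology on $KK$.

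We also do not need Ozawa's description of the traces on the sequence algebra [Oz], because we only classify approximate embeddings whose invariants come from $B$. The proof of Theorem 1 uses nuclearity of $B$ only through exactness.

Several ideas are borrowed, and are proved here in the form needed. The excision argument of Lemma 4.2 follows Kirchberg, [EK] and Matui–Sato [MS]. Theorem 4.4(c) contains a proof of approximate stable uniqueness in the sense of Dadarlat–Eilers [DE], using quasicentral approximate units as in [GS]. Hahn–Banach arguments on traces appear in [Oz, CETWW]. The extension in the infinite case is a variant of that in [BG]. The $K$-theory bookkeeping in Section 7.3 follows [CGSTW].

## 2. Quoted results

Besides (1) and textbook C\*-algebra theory, we use the following.

**(Q1) Regularity** [JS, GJS, R2, Ha]. The algebra $\mathcal Z$ is simple and infinite dimensional, has a unique trace, and is isomorphic to $\mathcal Z^{\otimes\infty}$. Let $B$ be unital, simple, exact and $\mathcal Z$-stable. If $T(B)=\emptyset$, then $B$ is purely infinite. Otherwise $B$ has strict comparison: if $a,b\in M_k(B)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$, then for each $\varepsilon>0$ there is $v$ with $v^*v=(a-\varepsilon)_+$ and $vv^*\in\overline{bM_k(B)b}$.

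**(Q2) Connes' theorem** [Co]. If $A$ is separable and nuclear and $\tau\in T(A)$, then $\pi_\tau(A)''$ is hyperfinite. Hence it has a unital trace-preserving embedding into the hyperfinite II$_1$ factor $\mathcal R$.

**(Q3) Excision** [AAP, Proposition 2.2]. For a pure state $f$ of a C\*-algebra $S$, there is a net of positive contractions $g\in S$ with $f(g)=1$ and $\|gxg-f(x)g^2\|\to0$ for all $x\in S$.

**(Q4) Kasparov theory** [Ka], [Bl, 17.6, 18.5.3, 19.5, 20.10.2]. Let all algebras be separable, and let $A$ be nuclear.

- (a) Every element of $KK(A,I)$ is given by two representations of $A$ on $\ell^2(I)$ that agree modulo compact operators.
- (b) A cycle of class zero becomes operator homotopic to a degenerate cycle after adding a degenerate cycle.
- (c) An extension $0\to I\to E\to M\to0$ gives a six-term exact sequence for $KK(A,\cdot)$. For a homomorphism $\theta:A\to M$, the boundary of $[\theta]$ in $KK^1(A,I)=\operatorname{Ext}(A,I)$ is, up to sign, the class of the pulled-back extension.

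**(Q5) Coefficient theorems** [RS, DL]. If $A$ is separable and satisfies the UCT, and $I$ is separable, there are natural exact sequences
$$0\to\operatorname{Ext}(K_*A,K_{*+1}I)\to KK(A,I)\to\operatorname{Hom}(K_*A,K_*I)\to0,$$
$$0\to\operatorname{Pext}(K_*A,K_{*+1}I)\to KK(A,I)\to\operatorname{Hom}_\Lambda(\underline KA,\underline KI)\to0.$$
Here Pext consists of the *pure* extensions: those that split over each finitely generated subgroup of the quotient. As usual, we identify the standard models of $K$-theory with coefficients (see [KS, Theorem 8.1]).

**(Q6) Voiculescu's theorem** [Vo]. Two faithful unital representations of a separable C\*-algebra on a separable Hilbert space are approximately unitarily equivalent if their ranges contain no nonzero compact operator.

**(Q7) Elliott's intertwining** [R1, Corollary 2.3.4]. If two homomorphisms between unital separable C\*-algebras are mutually inverse up to approximate unitary equivalence, each is approximately unitarily equivalent to an isomorphism.

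For nonseparable $D$, put $KK(A,D)=\varinjlim KK(A,D_0)$, with the limit over separable subalgebras $D_0$. Separable subextensions of an extension are cofinal, so the six-term sequence passes to the limit.

Any countably many separable subalgebras lie in a single one, and $\underline K(A)$ is countable. So the Hom, $\operatorname{Hom}_\Lambda$, Ext and Pext groups above commute with this limit; for the last two, describe extensions by cocycles. Thus (Q5) holds for all $I$.

## 3. The extension

Fix $B$ as in Theorem 1. Let $B_\infty=\ell^\infty(B)/c_0(B)$, and let $\iota$ be the embedding of $B$ as constant sequences. We define a norm $\|\cdot\|_\#\le\|\cdot\|$ on $B$ and an extension
$$0\to J\xrightarrow{j}E\xrightarrow{q}M\to0,\qquad J=\{(b_n):\|b_n\|_\#\to0\},\qquad \iota(B)\subseteq E\subseteq B_\infty .$$

*Finite case, $T(B)\ne\emptyset$.* Put $\|b\|_\#=\sup_\tau\tau(b^*b)^{1/2}$, $E=B_\infty$ and $M=E/J$.

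*Infinite case, $T(B)=\emptyset$.* Represent $B$ irreducibly on a Hilbert space $H$ with orthonormal basis $(\xi_k)_{k\ge1}$. Put
$$\|b\|_\#=\sum_k2^{-k-1}(\|b\xi_k\|+\|b^*\xi_k\|).$$
Let $E$ consist of the strong\*-convergent sequences, let $M=\mathcal B(H)$, and let $q$ be the limit map. It is onto by Kaplansky's density theorem.

Replacing $B$ by $M_k(B)$ amplifies the extension, so all results below also hold for matrices.

Call a unital homomorphism $\theta:C\to M$ **large** if it is injective and, in the finite case,
$$\liminf_n\min_{\tau\in T(B)}\tau(b_n)>0$$
whenever a positive sequence $(b_n)$ represents $\theta(c)$ for some nonzero $c\in C_+$.

**Diagonal principle** (Kirchberg's $\varepsilon$-test). *Consider countably many unknowns in $B_\infty$, each with a prescribed norm bound. Impose countably many conditions $p(x)=0$ or $p(x)\in J$, where each $p$ is a \*-polynomial with coefficients in $B_\infty$. If every finite subsystem can be solved up to arbitrarily small error in norm, the whole system has a solution.*

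*Proof.* Choose sequences $x^{(k)}$ obeying the bounds, and integers $n_1<n_2<\cdots$, such that for $n\ge n_k$ the terms $x^{(k)}_n$ satisfy the first $k$ conditions up to $1/k$. Here equations are measured in $\|\cdot\|$ and memberships in $\|\cdot\|_\#$. Put $x_n=x_n^{(k)}$ for $n_k\le n<n_{k+1}$. ∎

## 4. Lifts

Let $C$ be unital, separable and nuclear, and let $\theta:C\to M$ be large. Put $P=q^{-1}(\theta(C))$ and $\pi=\theta^{-1}q:P\to C$. Call a separable unital C\*-subalgebra $S\subseteq P$ *admissible* if $\pi(S)=C$. Every separable subset of $P$ lies in an admissible subalgebra.

**Lemma 4.1.** *Let $g\in P$ be a positive contraction with $\|\pi(g)\|=1$, and let $b\in J_+$. There is $v\in J$ with $v^*v=b$ and $gv=v$.*

*Proof.* Represent $g$ by positive contractions $g_n$, and $b$ by positive $b_n$. Fix $\varepsilon\in(0,1)$ and put $g'_n=(g_n-1+\varepsilon)_+$. Then $(g'_n)$ represents $\theta(c)$ for a nonzero $c\in C_+$.

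In the finite case, $d_\tau(g_n')\ge\tau(g'_n)$ is bounded away from zero for large $n$, uniformly in $\tau$. On the other hand, $d_\tau((b_n-\varepsilon)_+)\le\|b_n\|_\#/\varepsilon\to0$. For large $n$, (Q1) gives $v_n$ with $v_n^*v_n=(b_n-2\varepsilon)_+$ and $v_nv_n^*\in\overline{g_n'Bg_n'}$.

In the infinite case, $g'_n\ne0$ for large $n$. So $\overline{g_n'Bg_n'}$ contains infinitely many orthogonal projections equivalent to $1$. These tend to zero strongly, so one of them is $s_ns_n^*$ for an isometry $s_n$ with $\|s_ns_n^*\|_\#<1/n$. Put $v_n=s_nb_n^{1/2}$.

In both cases $v=(v_n)$ lies in $J$, with $v^*v\le b$, $\|v^*v-b\|\le2\varepsilon$ and $\|gv-v\|\le\varepsilon\|v\|$. Apply the diagonal principle. ∎

**Lemma 4.2.** *Let $S$ be admissible and $\Phi:C\to M_k(J)$ completely positive. There is a row $v\in M_{1,k}(J)$ with $v^*xv=\Phi(\pi(x))$ for all $x\in S$.*

*Proof.* Let $\mathcal C$ be the set of $\Phi$ for which this holds for every admissible $S$. Since $\|v\|^2=\|\Phi(1)\|$, the diagonal principle shows that $\mathcal C$ is point-norm closed.

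*Step 1: $\mathcal C$ is closed under sums.* Choose $v$ for $(\Phi,S)$. Then choose $v'$ for $(\Phi',S')$, where $S'$ is generated by $S$ and the entries of $v$. For $y\in S'\cap J$ we have $(yv')^*(yv')=\Phi'(0)=0$. Hence $v^*xv'=0$ for $x\in S$, and $v+v'$ works for $\Phi+\Phi'$.

*Step 2: $\mathcal C$ contains every map*
$$c\mapsto\sum_{i,l=1}^mf(c_i^*cc_l)\,b_i^*b_l,\tag{3}$$
*where $f$ is a pure state of $C$, $c_i\in C$ and $b_i\in M_{1,k}(J)$.*

Let $e\in J_+$. Excise the pure state $f\pi$ of $S$ by elements $g$ as in (Q3). Lemma 4.1 gives $v\in J$ with $v^*v=e$ and $gv=v$, so
$$v^*xv=v^*gxgv\approx f\pi(x)\,e.$$
By the diagonal principle, some $v\in J$ satisfies $v^*xv=f\pi(x)e$ for all $x\in S$. Lift each $c_i$ to $\tilde c_i\in S$. The row $\sum_l\tilde c_lvb_l$ implements (3) with $b_i^*eb_l$ in place of $b_i^*b_l$. Now let $e$ run through an approximate unit of $J$.

*Step 3: sums of maps (3) are dense.* By nuclearity, $\Phi$ is a point-norm limit of compositions $\Theta\Psi$ of completely positive maps $\Psi:C\to M_m$ and $\Theta:M_m\to M_k(J)$. Factor the positive matrix $[\Theta(e_{il})]$ as $Z^*Z$. The rows of $Z$ express $\Theta$ as a finite sum of maps $e_{il}\mapsto b_i^*b_l$.

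Next, $\Psi(c)_{il}=\omega(e_{il}\otimes c)$ for a positive functional $\omega$ on $M_m(C)$. By Krein–Milman it suffices to treat multiples of pure states. For these, $\Psi(c)_{il}=\langle\xi_i,\sigma(c)\xi_l\rangle$, with $\sigma$ an irreducible representation of $C$. Fix a unit vector $\xi$, with vector state $f$. By Kadison transitivity, $\xi_i=\sigma(c_i)\xi$ for some $c_i\in C$. Hence $\Psi(c)_{il}=f(c_i^*cc_l)$. ∎

We now add a trivial extension to an admissible $S$. Put $I=S\cap J$. Let $\eta$ be a unital representation of $C$ on a countably generated Hilbert $I$-module $X$. Put $Y=I\oplus X$ and $\mathcal K=\mathcal K(Y)$. Embed $S$ in $\mathcal L(Y)\oplus C$ by
$$x\mapsto\big(x\oplus\eta\pi(x),\ \pi(x)\big),$$
and identify $\mathcal K$ with $\mathcal K\oplus0$. Then $S_\eta=S+\mathcal K$ is an extension of $C$ by $\mathcal K$, and $S\cap\mathcal K=I$.

**Proposition 4.3.** *The inclusion $S\to P$ extends to a \*-homomorphism $w:S_\eta\to P$ with $w(\mathcal K)\subseteq J$.*

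*Proof.* Let $(\xi_i)$ be a dense sequence in $X$. For each $k$, the map $c\mapsto[\langle\xi_i,\eta(c)\xi_l\rangle]_{i,l\le k}$ is completely positive. Lemma 4.2 and the diagonal principle give $v_i\in J$ with $v_i^*xv_l=\langle\xi_i,\eta\pi(x)\xi_l\rangle$ for all $i,l$ and all $x\in S$.

Taking $x=1$ shows that $\xi_i\mapsto v_i$ is isometric. It therefore extends to a map $W:X\to J$ with
$$W(\xi)^*xW(\xi')=\langle\xi,\eta\pi(x)\xi'\rangle .$$
This map is linear and right $I$-linear, and it satisfies $xW(\xi)=W(\eta\pi(x)\xi)$. Each of these identities follows by expanding $z^*z$, where $z$ is the difference of its two sides. In particular $I\,W(X)=0$.

Extend $W$ to $Y$ by $W(b,\xi)=b+W(\xi)$. Then $W(y)^*W(y')=\langle y,y'\rangle$ and $xW(y)=W(xy)$, for $y,y'\in Y$ and $x\in S$.

An inner-product-preserving map induces a \*-homomorphism on compact operators:
$$w:\mathcal K\to J,\qquad w\big(y\langle y',\cdot\rangle\big)=W(y)W(y')^*.$$
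Indeed, the norm of $\sum_i y_i\langle y_i',\cdot\rangle$ equals $\|[\langle y_i,y_l\rangle]^{1/2}[\langle y'_i,y'_l\rangle]^{1/2}\|$, and so depends only on inner products.

This $w$ is the identity on $I$, and $w(xk)=xw(k)$ for $x\in S$ and $k\in\mathcal K$. Hence $w(x+k)=x+w(k)$ is a well-defined \*-homomorphism on $S_\eta$. ∎

Now let $A$ be separable and nuclear, not necessarily unital, and let $\theta:A\to M$ be an injective homomorphism. A *lift* is a \*-homomorphism $\phi:A\to E$ with $q\phi=\theta$.

Two lifts give a Kasparov cycle $(\phi,\psi,1)$, with class $[\phi,\psi]\in KK(A,J)$. By split exactness, this is the unique element mapping to $[\phi]-[\psi]$ in $KK(A,\psi(A)+J)$. It follows that:

- $j_*[\phi,\psi]=[\phi]-[\psi]$ and $[\phi,\chi]+[\chi,\psi]=[\phi,\psi]$;
- $[\operatorname{Ad}u\circ\psi,\psi]=0$ for every unitary $u\in1+J$;
- for unital lifts, the induced map $K_1(A)\to K_1(J)$ is $[u]\mapsto[\phi(u)\psi(u)^*]$.

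**Theorem 4.4.** *Suppose that the unital extension of $\theta$ to the forced unitization $C=A^\dagger$ is large.*

*(a) If $[\theta]\in q_*KK(A,E)$, then $\theta$ has a lift.*

*(b) For every lift $\psi$ and every $x\in KK(A,J)$, there is a lift $\phi$ with $[\phi,\psi]=x$.*

*(c) Two lifts satisfy $[\phi,\psi]=0$ if and only if they are conjugate by a unitary in $1+J$.*

*Proof.* Extend representations of $A$ unitally to $C$. Note that if $s:A\to S_\eta$ is a \*-homomorphic section over $A$, then $ws$ is a lift.

(a) By (Q4c), for a suitable admissible $S$, the extension $0\to I\to S\cap\pi^{-1}(A)\to A\to0$ is zero in $\operatorname{Ext}(A,I)$. By definition, it then splits after stabilizing and adding a split extension. Stabilizing amounts to adding the zero representation on $\ell^2(I)$. So some $S_\eta$ has a section over $A$.

(b) Choose an admissible $S\supseteq\psi(A)$ such that $x$ comes from some $x_0\in KK(A,I)$. Represent $x_0$ by a pair $(\sigma,\eta)$ as in (Q4a). Then $\psi\oplus\sigma$ and $\psi\oplus\eta$ define sections of $S_\eta$. Their difference class in $KK(A,\mathcal K)$ is the image of $x_0$ under the inclusion $I\subseteq\mathcal K$.

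The map $w$ takes the second section to $\psi$, and the first to some lift $\phi$. Since $w$ is the identity on $I$, we get $[\phi,\psi]=x$.

(c) One direction was noted above. For the other, choose an admissible $S$ containing both ranges, with $[\phi,\psi]=0$ in $KK(A,I)$. The cycle $(\phi,\psi,1)$ is then zero in $KK(C,I)=KK(A,I)\oplus KK(\mathbb C,I)$.

Apply (Q4b), and cut down by the image of $1_C$ so that all representations are unital. The operator of a unital degenerate cycle is a unitary intertwiner, so the added cycle has the form $(\eta,\eta,1)$. On $Y$, put
$$\phi'=\phi\oplus\eta,\qquad\psi'=\psi\oplus\eta,\qquad\mathcal A=\phi'(C)+\mathcal K=\psi'(C)+\mathcal K,$$
and let $\mathcal D=\{T\in\mathcal L(Y):[T,\mathcal A]\subseteq\mathcal K\}$.

The operator homotopy is a norm-continuous path in $\mathcal D$, unitary modulo $\mathcal K$. It runs from $1$ to a unitary $T$ with $\operatorname{Ad}T\circ\phi'=\psi'$. So the image of $T$ in $\mathcal D/\mathcal K$ is a product of exponentials. That is,
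$$T=u\,e^{ih_1}\cdots e^{ih_m},\qquad u\in1+\mathcal K\text{ unitary},\quad h_1,\dots,h_m\in\mathcal D_{sa}.$$

Let $(e_n)$ be an approximate unit of $\mathcal K$ that is quasicentral for $\mathcal A$. For $h\in\mathcal D_{sa}$ and $a\in\mathcal A$ we have $[h,a]\in\mathcal K$, so $[e_nhe_n,a]\to[h,a]$. These derivations of $\mathcal A$ are uniformly bounded. Summing the exponential series gives
$$\operatorname{Ad}e^{ie_nhe_n}\to\operatorname{Ad}e^{ih}\quad\text{pointwise on }\mathcal A.$$
Hence there are unitaries $u_n\in1+\mathcal K$ with $\operatorname{Ad}u_n\circ\phi'\to\psi'$ pointwise.

In $S_\eta$, this says that $\operatorname{Ad}u_n\circ\phi\to\psi$. The map $w$ fixes both $\phi$ and $\psi$. So $\operatorname{Ad}w(u_n)\circ\phi\to\psi$ in $E$, with $w(u_n)\in1+J$. Apply the diagonal principle. ∎

## 5. Traces

In this section we are in the finite case. Put $V=\operatorname{Aff}T(B)$ and $V_\infty=\ell^\infty(V)/c_0(V)$, which contains $V$ as the constants. For a self-adjoint matrix $h=(h_n)$ over $E$ or $M$, put $\operatorname{tr}(h)=(\hat h_n)\in V_\infty$. Every unknown below ranges over a ball of prescribed radius.

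**Lemma 5.1.** *Let $p_1,\dots,p_m$ be self-adjoint \*-polynomials in a tuple $x$, with coefficients in $B$, and let $f_1,\dots,f_m\in V$. Suppose that for all $\tau_1,\dots,\tau_m\in T(B)$, some $x$ in $B$ satisfies $\tau_i(p_i(x))<f_i(\tau_i)$ for all $i$. Then some $x$ in $B$ satisfies $\tau(p_i(x))<f_i(\tau)$ for all $i$ and all $\tau\in T(B)$.*

*Proof.* Let $\Sigma\subseteq V^m$ be the closure of the set of tuples $(\widehat{p_i(x)}-f_i)_i$. We first show that $\Sigma$ is convex.

The trace of $\mathcal Z$ generates a II$_1$ factor. Choose positive contractions $h_n\in\mathcal Z$ converging in 2-norm to a projection of trace $\frac12$. Write $B=B\otimes\mathcal Z^{\otimes\infty}$, and place $h_n$ in the $n$th copy of $\mathcal Z$. Then $(h_n)$ defines a projection $e\in M$ commuting with $B$.

As $\mathcal Z$ has a unique trace, $\tau(h_nb)=\tau_{\mathcal Z}(h_n)\tau(b)$ whenever $b$ commutes with the $n$th copy. Thus $\operatorname{tr}(eb)=\frac12\hat b$ for all $b\in B_{sa}$.

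Given tuples $x$ and $y$, put
$$z_n=h_n^{1/2}xh_n^{1/2}+(1-h_n)^{1/2}y(1-h_n)^{1/2}.$$
These tuples obey the same norm bounds. In $M$ we have $p_i(z)=ep_i(x)+(1-e)p_i(y)$. Therefore $\widehat{p_i(z_n)}\to\frac12\big(\widehat{p_i(x)}+\widehat{p_i(y)}\big)$ in $V$, and $\Sigma$ is convex.

If the conclusion fails, $\Sigma$ misses the open convex cone of strictly negative tuples. Hahn–Banach then gives a nonzero positive functional on $V^m$ that is nonnegative on $\Sigma$. The states of $V$ are the evaluations at traces. So this functional is $(g_i)\mapsto\sum c_ig_i(\tau_i)$, with the $c_i\ge0$ not all zero. This contradicts the hypothesis for $\tau_1,\dots,\tau_m$. ∎

Given traces $\tau_n\in T(B)$ and a free ultrafilter $\omega$, let $N$ be the tracial ultraproduct of the algebras $N_n=\pi_{\tau_n}(B)''$. Call $N$ a *fibre*. By Kaplansky's theorem, the natural map $M\to N$ sends balls onto balls.

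**Lemma 5.2.** *(a) Consider a countable system of \*-polynomial equations with coefficients in $M$. Suppose that in every fibre, each finite subsystem can be solved up to arbitrarily small error in 2-norm. Then the system has a solution in $M$.*

*(b) If $h\in M_{sa}$ and $\operatorname{tr}(h)=0$, then $h$ has centre-valued trace zero in every fibre.*

*Proof.* (a) Take a finite subsystem $r_1=\dots=r_k=0$ and $\varepsilon>0$. Lift the coefficients of the $r_i$ to sequences, so that $\sum r_i^*r_i$ gives polynomials $p_n$ over $B$.

We claim that for all large $n$ and each $\tau\in T(B)$, some $x$ satisfies $\tau(p_n(x))<\varepsilon$. Otherwise there are counterexamples $\tau_n$ for an infinite set of $n$. A free ultrafilter containing that set gives a fibre violating the hypothesis.

By Lemma 5.1 with $m=1$, for all large $n$ some $x_n$ satisfies $\sup_\tau\tau(p_n(x_n))<\varepsilon$. Now diagonalize as in Section 3.

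(b) Let $z\in N$ be a central positive contraction, represented by positive contractions $z_n$. Centrality gives
$$\lim_\omega\sup_{u\in U(N_n)}\|uz_nu^*-z_n\|_2=0.$$
By Dixmier's averaging theorem, we may therefore take each $z_n$ central. Then $\tau_n(z_n\,\cdot)$ is a positive tracial functional on $B$ of norm at most one. So $|\tau_n(z_nh_n)|\le\|\hat h_n\|\to0$. ∎

**Theorem 5.3** (cf. [CETW]). *Let $A$ be unital, separable and nuclear.*

*(a) Every unitary of $M$ is an exponential, and so lifts to a unitary of $E$.*

*(b) Unital homomorphisms $\theta_1,\theta_2:A\to M$ with $\operatorname{tr}\theta_1=\operatorname{tr}\theta_2$ are unitarily equivalent.*

*(c) Given positive unital linear maps $\gamma_n:\operatorname{Aff}T(A)\to V$, there is a unital homomorphism $\theta:A\to M$ with $\operatorname{tr}\theta(a)=(\gamma_n(\hat a))_n$ for all $a\in A_{sa}$.*

*(d) The map $\operatorname{tr}:K_0(M)\to V_\infty$ is an isomorphism, $K_1(M)=0$, and $K_*(M;\mathbb Z/n)=0$.*

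*Proof.* (a) For a unitary $u$, consider the equations
$$v^*v=vv^*=1,\qquad v^2=u,\qquad v+v^*=2y^*y.$$
Borel functional calculus solves them in every fibre, so they have a solution in $M$. The spectrum of $v$ lies in a half circle, so $v$ and $v^2$ are exponentials.

(b) Let $(N,\sigma)$ be a fibre. The two maps $A\to N$ induce the same trace $\tau$ on $A$, so they extend normally to $\pi_\tau(A)''$. By Lemma 5.2(b), the extensions have the same centre-valued trace. By comparison of projections, they are unitarily equivalent on each finite-dimensional subalgebra.

By (Q2), the two maps are therefore approximately unitarily equivalent in 2-norm. Apply Lemma 5.2(a) to the equations $u^*u=uu^*=1$ and $u\theta_1(a)=\theta_2(a)u$, for $a$ in a countable dense set.

(c) Fix $n$ and write $\gamma=\gamma_n$. Given $\tau_1,\dots,\tau_m\in T(B)$, let $\sigma$ be their average and put $N=\pi_\sigma(B)''$. This algebra is of type II$_1$, as $B$ has no finite-dimensional representation. Each $\tau_i$ equals $\sigma(z_i\,\cdot)$ for a central element $z_i\in N_+$.

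Take a finite partition of $1$ into nonzero central projections $e_l$, and put $\sigma_l=\sigma(e_l\,\cdot)/\sigma(e_l)$. Each $e_lN$ contains $\mathcal R$ unitally. By (Q2), there is a unital homomorphism from $A$ into this copy of $\mathcal R$ inducing the trace $\gamma^*\sigma_l$. The sum $\vartheta:A\to N$ of these maps satisfies
$$\tau_i\vartheta=\gamma^*\Big(\sum_l\tau_i(e_l)\sigma_l\Big).$$
If each $z_i$ is nearly constant on each $e_l$, the trace in parentheses is close to $\tau_i$. So we can make every $\tau_i\vartheta$ as weak\*-close to $\gamma^*\tau_i$ as we like.

Now take unknowns $x_a$ with $\|x_a\|\le\|a\|$, where $a$ runs through a countable dense unital $\mathbb Q[i]$-\*-subalgebra of $A$. Consider these inequalities:

- $\tau(r(x)^*r(x))<1/n$, for the first $n$ of the relations $r(x)=0$ saying that $a\mapsto x_a$ is a unital \*-homomorphism;
- $\pm\tau(\operatorname{Re}x_a)<\pm\gamma_n(\hat a)(\tau)+1/n$, for the first $n$ self-adjoint elements $a$.

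The maps $\vartheta$ and Kaplansky's theorem verify the hypothesis of Lemma 5.1. So some $x^{(n)}$ in $B$ satisfies these inequalities for all $\tau$. Put $\theta(a)=(x_a^{(n)})_n$ and extend by continuity.

(d) Part (a), applied to matrices, gives $K_1(M)=0$. By (b) with $A=\mathbb C^2$, projections in $M_k(M)$ of equal trace are equivalent. By (c) with $A=\mathbb C^2$, every $(f_n)$ with $0\le f_n\le1$ is the trace of a projection, and these elements generate the group $V_\infty$. So $K_0(M)\cong V_\infty$. This is a real vector space, so (2) gives the last claim. ∎

## 6. Lifts and total $K$-theory

We return to both cases. In each, $K_1(M)=0$, so $j_*$ is injective on $K_0(J)$.

**Lemma 6.1.** *For every countable abelian group $Q$, we have $\operatorname{Pext}(Q,K_i(J))=0$. Hence, if $A$ is separable and satisfies the UCT, then*
$$KK(A,J)\cong\operatorname{Hom}_\Lambda(\underline K(A),\underline K(J)).$$

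*Proof.* Let $A_0=\mathbb C$ if $i=0$, and $A_0=C_0(\mathbb R)$ if $i=1$, so that $K_i(J)=KK(A_0,J)$. Choose $\psi:A_0\to M_2(B)\subseteq M_2(E)$ with injective unitization. For this, use the projection $1\oplus0$, or a unitary with full spectrum in $\mathcal Z\subseteq B$. Since $B$ is simple, Theorem 4.4 applies to $\theta=q\psi$ and to $\theta\oplus\theta$.

A pure extension is given by a cocycle $c:Q\times Q\to K_i(J)$ that is a coboundary on each finitely generated subgroup. By Theorem 4.4(b), choose lifts $\chi_{s,t}$ of $\theta$ with $[\chi_{s,t},\psi]=c(s,t)$. Consider the system
$$\operatorname{Ad}u_{s,t}\circ(\phi_s\oplus\phi_t)=\phi_{s+t}\oplus\chi_{s,t}\qquad(s,t\in Q).$$
The unknowns are unitaries $u_{s,t}\in1+M_4(J)$ and lifts $\phi_s$ of $\theta$. Each lift is given by a single projection or unitary, so this system has the form required by the diagonal principle.

Put $f(s)=[\phi_s,\psi]$. By Theorem 4.4(c), a suitable $u_{s,t}$ exists exactly when
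$$f(s)+f(t)=f(s+t)+c(s,t).$$
By purity and Theorem 4.4(b), every finite subsystem is solvable. So the whole system is solvable, and $c$ is a coboundary. The second assertion follows from (Q5). ∎

From now on, $A$ is as in Theorem 1. Write $[\phi,\psi]_*$ for the $\Lambda$-morphism induced by $[\phi,\psi]$.

**Corollary 6.2.** *Let $\theta:A\to M$ be unital and large.*

*(a) If $\kappa\in KK(A,E)$ satisfies $q_*\kappa=[\theta]$ and $\kappa_*[1]=[1]$, then some unital lift has class $\kappa$.*

*(b) If $\psi$ is a unital lift and $\underline x:\underline K(A)\to\underline K(J)$ is a $\Lambda$-morphism killing $[1]$, then some unital lift $\phi$ has $[\phi,\psi]_*=\underline x$.*

*(c) Unital lifts with $[\phi,\psi]_*=0$ are unitarily equivalent in $E$.*

*Proof.* The unitization of $\theta\oplus0:A\to M_2(M)$ is the map $(a,\lambda)\mapsto\theta(a)\oplus\lambda$ on $A\oplus\mathbb C$. It is large, so Theorem 4.4 applies.

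Suppose that $\phi'$ lifts $\theta\oplus0$ and that $[\phi'(1)]=[1]$ in $K_0(E)$. The difference class of the projections $\phi'(1)$ and $1\oplus0$ is then zero in $K_0(J)$. By Theorem 4.4(c) for the algebra $\mathbb C$, a unitary in $1+M_2(J)$ conjugates $\phi'$ to $\phi\oplus0$, where $\phi$ is a unital lift of $\theta$. This conjugation changes none of the $KK$-classes. So in (a) and (b) it suffices to find a suitable $\phi'$.

(a) Theorem 4.4(a) gives a lift $\psi'$ of $\theta\oplus0$. By exactness, $\kappa-[\psi']=j_*x$ for some $x\in KK(A,J)$. Theorem 4.4(b) gives $\phi'$ with $[\phi',\psi']=x$, and so $[\phi']=\kappa$.

(b) Combine Lemma 6.1 with Theorem 4.4(b).

(c) By Lemma 6.1 and Theorem 4.4(c), some unitary conjugates $\phi\oplus0$ to $\psi\oplus0$. It commutes with $1\oplus0$, so its upper left corner is the required unitary. ∎

## 7. Proofs of the theorems

The invariant is constant on approximate unitary equivalence classes. Embeddings induce faithful morphisms, because all traces on $B$ are faithful. It remains to prove existence and uniqueness.

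### 7.1. Returning from $B_\infty$ to $B$

The map $\underline K(B)\to\underline K(B_\infty)$ is injective. To see this, note that $K_*(D)\to K_*(D_\infty)$ is injective for every $D$. Indeed, an equivalence of projections, or a finite chain of close unitaries, can be lifted and evaluated at a late coordinate. For coefficients, take $D=B\otimes\mathbb I_n$; then $D\to D_\infty$ factors through $B_\infty\otimes\mathbb I_n$.

A *reindexing* is an endomorphism $(b_n)\mapsto(b_{r(n)})$ of $B_\infty$, where $r(n)\to\infty$. Reindexings preserve $E$ and $J$, and fix $\iota(B)$. The following device is due to Kirchberg, Phillips [Ph] and Gabe [Ga].

**Lemma 7.1.** *If a unital homomorphism $\phi:A\to B_\infty$ is unitarily equivalent to all its reindexings, then it is unitarily equivalent to $\iota\phi_0$ for a unital homomorphism $\phi_0:A\to B$.*

*Proof.* By the Choi–Effros theorem, lift $\phi$ to unital completely positive maps $\phi_n:A\to B$. Fix a finite set $F\subseteq A$ and $\varepsilon>0$. For all large $m$ and $n$, the maps $\phi_m$ and $\phi_n$ are unitarily conjugate up to $\varepsilon$ on $F$. Otherwise a sequence of counterexamples would give two inequivalent reindexings.

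Hence there are $n_1<n_2<\cdots$ and unitaries $u_k\in B$ such that $\operatorname{Ad}u_k\circ\phi_{n_k}$ is pointwise Cauchy. Its limit $\phi_0$ is a homomorphism. The map $\iota\phi_0$ is unitarily equivalent to a reindexing of $\phi$, and hence to $\phi$. ∎

### 7.2. Theorem 1 in the infinite case

Here $\mathsf a$ is an isomorphism for $B$, by (1). Since $\mathsf a\zeta_n=\nu$, a morphism of invariants is just a $\Lambda$-morphism $\underline\alpha$ preserving $[1]$.

*Existence.* By (Q5), choose $\kappa\in KK(A,B)$ inducing $\underline\alpha$. Choose any faithful unital representation $\theta:A\to\mathcal B(H)=M$. Since $K_*(M)=0$, we have $KK(A,M)=0$. So Corollary 6.2(a) gives a unital lift $\phi$ with class $\iota_*\kappa\in KK(A,E)$.

Every reindexing of $\phi$ lifts $\theta$ and has the same class. The map $j_*$ is an isomorphism on $KK(A,\cdot)$, so Corollary 6.2(c) shows that all these lifts are unitarily equivalent. Lemma 7.1 now gives $\phi_0:A\to B$. It is injective because $\phi$ is. It induces $\underline\alpha$ because $\underline K(B)\to\underline K(B_\infty)$ is injective.

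*Uniqueness.* Let $\phi,\psi:A\to B$ be unital embeddings that agree on $\underline K$. The algebra $B$ contains no nonzero compact operator, so (Q6) applies in $\mathcal B(H)$. The unitaries of $B$ are strong\*-dense in those of $\mathcal B(H)$. Hence there is a unitary $u=(u_n)\in B_\infty$ with
$$\|u_n\phi(a)u_n^*-\psi(a)\|_\#\to0\qquad(a\in A).$$
Thus $\phi'=\operatorname{Ad}u\circ\iota\phi$ and $\iota\psi$ lift the same large map. They agree on total $K$-theory as maps into $B_\infty$.

The algebra $J$ is hereditary in $B_\infty$. It is full, since it contains the range projection of an isometry $(s_n)$ as in Lemma 4.1. So $\underline K(J)\to\underline K(B_\infty)$ is an isomorphism, and $[\phi',\iota\psi]_*=0$. By Corollary 6.2(c), $\iota\phi$ and $\iota\psi$ are unitarily equivalent in $B_\infty$. That is, $\phi$ and $\psi$ are approximately unitarily equivalent. ∎

### 7.3. Theorem 1 in the finite case

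Identify $K_0(M)$ with $V_\infty$. Let $\partial:V_\infty\to K_1(J)$ be the exponential map. Thus $\partial\operatorname{tr}(p)=[e^{2\pi ih}]$ when $h$ is a self-adjoint lift of a projection $p$.

**Lemma 7.2.** *There is a homomorphism $\delta:K^{\rm alg}(E)\to K_1(J)$ with*
$$j_*\delta=\mathsf a,\qquad\delta\,{\rm Th}(\hat h)=\partial\operatorname{tr}(h),\qquad\delta[u]=[u]\ \text{ for unitaries }u\in1+M_k(J).$$
*Its kernel is invariant under reindexing, and $\delta\iota_*$ is injective on $K^{\rm alg}(B)$.*

*Proof.* Let $L=\operatorname{tr}K_0(E)$. We claim that
$$L=\{(f_n)\in V_\infty:\operatorname{dist}(f_n,\rho K_0(B))\to0\}.\tag{4}$$
The inclusion $\subseteq$ follows by lifting projections. Conversely, let $x_n\in K_0(B)$ have bounded traces. After adding a fixed multiple of $[1]$, we may assume that $0<\rho(x_n)<k$ for all $n$. By (Q1), $x_n=[p_n]$ for projections $p_n\in M_k(B)$. This proves (4). In particular, $L$ is closed.

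Ultralimits of traces on $B$ are traces on $E$. So $\hat h\mapsto\operatorname{tr}(h)$ is a well-defined contraction $\operatorname{Aff}T(E)\to V_\infty$. It is onto by Theorem 5.3(d). Put
$$G=K^{\rm alg}(E)\big/\{{\rm Th}(\hat h):\operatorname{tr}(h)=0\}.$$
The six-term sequence gives the first exact sequence below. The second follows from (1), because $L$ is closed.
$$0\to V_\infty/L\xrightarrow{\ \partial\ }K_1(J)\xrightarrow{j_*}K_1(E)\to0,$$
$$0\to V_\infty/L\xrightarrow{\rm Th}G\xrightarrow{\ \mathsf a\ }K_1(E)\to0.$$

The map $K_1(J)\to G$ given by $[u]\mapsto[u]$ is well defined, because $e^{2\pi ih}$ is trivial in $G$ for $h\in M_k(J)_{sa}$. By the formula for $\partial$, it is compatible with the two sequences. So it is an isomorphism, and its inverse defines $\delta$. The kernel of $\delta$ is $\{{\rm Th}(\hat h):\operatorname{tr}(h)=0\}$, which is invariant under reindexing.

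Finally, suppose that $\delta\iota_*z=0$. Applying $j_*$ gives $\iota_*\mathsf az=0$, so $z={\rm Th}(f)$ for some $f\in V$. Then $\partial f=0$, so $f\in L$. By (4), $f\in\overline{\rho K_0(B)}$, and hence $z=0$. ∎

Fix a faithful morphism $(\underline\alpha,\beta,\gamma)$. Call a unital homomorphism $\phi:A\to E$ a *realization* if
$$\underline K(\phi)=\iota_*\underline\alpha,\qquad\operatorname{tr}\phi(a)=\gamma(\hat a)\ \ (a\in A_{sa}),\qquad\delta\phi_*=\delta\iota_*\beta.\tag{5}$$
The middle condition makes $q\phi$ large. Indeed, for nonzero $a\ge0$, the function $\gamma(\hat a)$ is strictly positive on the compact set $T(B)$.

**Step 1. Any two realizations $\phi$ and $\psi$ are unitarily equivalent.**

By Theorem 5.3(a) and (b), we may assume that $q\phi=q\psi$. We have $j_*[\phi,\psi]_*=0$. By Theorem 5.3(d), $j_*$ is injective on $K_0(J)$ and on every $K_i(J;\mathbb Z/n)$. So $[\phi,\psi]_*$ vanishes except possibly on $K_1(A)$. There,
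$$[\phi,\psi]_*[u]=[\phi(u)\psi(u)^*]=\delta\phi_*[u]-\delta\psi_*[u],\tag{6}$$
which is zero by (5). Apply Corollary 6.2(c).

**Step 2. Some unital $\psi:A\to E$ satisfies the first two conditions in (5).**

By Theorem 5.3(c), choose $\theta:A\to M$ with $\operatorname{tr}\theta(a)=\gamma(\hat a)$. It is large. Choose $\kappa\in KK(A,B)$ inducing $\underline\alpha$.

Since $V_\infty$ is divisible and $K_1(M)=0$, the UCT gives $KK(A,M)=\operatorname{Hom}(K_0(A),V_\infty)$. Under this identification, $q_*\iota_*\kappa$ is $\rho\alpha_0$ and $[\theta]$ is $\gamma\rho$. These agree, so Corollary 6.2(a) gives $\psi$.

This step did not use $\beta$. By Lemma 7.2 and naturality,
$$\delta\psi_*{\rm Th}=\delta\iota_*{\rm Th}\,\gamma,\qquad\delta\psi_*\zeta_n=\delta\iota_*\zeta_n\underline\alpha,\qquad j_*\delta\psi_*=\iota_*\alpha_1\mathsf a.\tag{7}$$

**Step 3. A realization exists.**

By (7), the homomorphism $\delta\iota_*\beta-\delta\psi_*$ kills the images of ${\rm Th}$ and of all $\zeta_n$. It also takes values in $\ker j_*=\partial(V_\infty)$. So it equals $s\circ\mathsf a$ for a homomorphism $s:K_1(A)\to\partial(V_\infty)$.

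We have $s\nu=s\,\mathsf a\zeta_n=0$. We also have $\mu s=0$, by (2), since $\partial(V_\infty)$ is divisible. Therefore $s$, with zero in all other components, is a $\Lambda$-morphism $\underline x:\underline K(A)\to\underline K(J)$. It kills $[1]$, and $j_*\underline x=0$.

Corollary 6.2(b) gives a unital lift $\phi$ of $\theta$ with $[\phi,\psi]_*=\underline x$. It has the same traces and total $K$-theory as $\psi$. Formula (6) gives
$$\delta\phi_*=\delta\psi_*+s\,\mathsf a=\delta\iota_*\beta.$$
So $\phi$ is a realization.

**Step 4. Conclusion.**

Reindexings fix constant sequences and preserve $\ker\delta$, so they take realizations to realizations. By Steps 1 and 3 and Lemma 7.1, some realization has the form $\iota\phi_0$ with $\phi_0:A\to B$. The map $\phi_0$ is injective because $q\iota\phi_0$ is large.

The map $\iota_*$ is injective on $\underline K(B)$, and $\delta\iota_*$ is injective on $K^{\rm alg}(B)$. So (5) says that $\phi_0$ induces $(\underline\alpha,\beta,\gamma)$.

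If $\psi_0:A\to B$ induces the same morphism, then $\iota\psi_0$ is also a realization. By Step 1, $\phi_0$ and $\psi_0$ are approximately unitarily equivalent. ∎

### 7.4. Proof of Theorem 2

By (Q5), extend $\alpha_*$ to a $\Lambda$-morphism $\underline\alpha$. We need a compatible $\beta$. In the infinite case, take $\beta=\mathsf a^{-1}\alpha_1\mathsf a$.

In the finite case, take $\psi$ from Step 2. Let $G_0\subseteq K^{\rm alg}(A)$ be the subgroup generated by the images of ${\rm Th}$ and of all $\zeta_n$. By (7), $\delta\psi_*(G_0)$ lies in the image of the injection $\delta\iota_*$. So we can define
$$\beta_0=(\delta\iota_*)^{-1}\delta\psi_*:G_0\to K^{\rm alg}(B).$$
By (7), it satisfies $\beta_0{\rm Th}={\rm Th}\,\gamma$, $\beta_0\zeta_n=\zeta_n\underline\alpha$ and $\mathsf a\beta_0=\alpha_1\mathsf a$.

The group $\ker\mathsf a\subseteq K^{\rm alg}(B)$ is divisible, by (1). So $K^{\rm alg}(B)\cong\ker\mathsf a\oplus K_1(B)$, with $\mathsf a$ the second projection. By divisibility again, the first coordinate of $\beta_0$ extends to $K^{\rm alg}(A)$. Take $\alpha_1\mathsf a$ as the second coordinate. This gives $\beta$, and Theorem 1 gives the required embedding.

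Now suppose that both algebras satisfy all the hypotheses, and that $(\alpha_*,\gamma)$ is an isomorphism. The five lemma, applied to (2) and (1), shows that $\underline\alpha$ and $\beta$ are bijective. The morphism $(\underline\alpha,\beta,\gamma)$ and its inverse are faithful, as the algebras are simple.

By Theorem 1, these morphisms are induced by embeddings that are mutually inverse up to approximate unitary equivalence. By (Q7), there is an isomorphism $A\to B$ inducing $(\alpha_*,\gamma)$. ∎
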